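\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Gross--Pitaevskii equation near a physical vacuum: the semiclassical limit and its boundary layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the semiclassical limit of the defocusing cubic Schr\"odinger equation for data of Thomas--Fermi type, whose limiting density vanishes simply at the edge of its support. The formal limit is the free boundary problem for a compressible gas in a physical vacuum.

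The existing WKB theory does not reach this regime, since the limiting amplitude is not in $H^1$. We prove that the wave function follows the Euler flow for as long as that flow is smooth, in dimensions one to three, with no symmetry assumption and with the sharp rate $\e^{2/3}$ in $L^2$. Along the moving boundary it is described by the Hastings--McLeod solution of the second Painlev\'e equation. The results apply to ground states released from a trap. The proof is built on a relative energy which resembles the Eulerian distance functional of Ifrim and Tataru.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the Gross--Pitaevskii equation
\begin{equation}\label{gp}
i\e \psi_t+\frac{\e^2}{2}\Delta\psi=(V+|\psi|^2)\psi, \qquad (t,x)\in[0,T]\times\R^d,\quad d\le 3,
\end{equation}
in the limit $\e\to0$. It describes a Bose--Einstein condensate in an external potential $V(t,x)$, and small $\e$ corresponds to the \emph{Thomas--Fermi regime}. We take $V$ real and smooth, with bounded spatial derivatives of all orders $\geq 2$. Then \eqref{gp} is well-posed on the whole interval $[0,T]$ in
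\[
\Sigma=\{\psi\in H^1(\R^d):\ x\psi\in L^2\},
\]
and Schwartz data give Schwartz solutions \cite{Ca11}.

A condensate at rest in a trap $V_0$ has a density close to $(\mu-V_0)_+$. Since the work of Stringari \cite{St}, Castin and Dum \cite{CD}, and Kagan, Surkov and Shlyapnikov \cite{KSS}, its motion after a change of the trap has been described as that of a compressible gas. Because the density vanishes simply, this gas is in a \emph{physical vacuum}: its edge is a free boundary, accelerated by the pressure.

We are not aware of a proof that solutions of \eqref{gp} behave in this way. There are two obstacles.
\begin{itemize}
\item The limiting amplitude behaves like the square root of the distance to the boundary. It fails to be in $H^1$, while the WKB theory requires it to be in $H^s$ with $s$ large.
\item Dispersion is a leading order effect in a layer around the boundary. This layer holds an energy of order $\e^2$, and errors of that size may change the phase of $\psi$ by $O(1)$.
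\end{itemize}
Our purpose is to justify the hydrodynamic description, at the level of the wave function and up to the boundary. There are four steps.
\begin{enumerate}[label=\alph*)]
\item We prove a \emph{stability} bound, uniform in $\e$, which compares any solution in $\Sigma$ with an explicit approximate solution attached to the Euler flow.
\item We deduce the \emph{WKB approximation}, with sharp rates.
\item We identify a \emph{universal boundary layer}, carried by the moving boundary.
\item We show that these results apply to \emph{ground states}.
\end{enumerate}

\subsection{The limiting flow}
The density and the current
\[
n=|\psi|^2,\qquad J=\e\im(\bar\psi\nabla\psi)
\]
satisfy $n_t+\dv J=0$. If we insert $\psi=\sqrt r\,e^{iS/\e}$ in \eqref{gp} and drop the quantum pressure $\e^2\Delta\sqrt r/(2\sqrt r)$, we find
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&r_t+\dv(r\nabla S)=0\\
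&S_t+\tfrac12|\nabla S|^2+r+V=0.
\end{aligned}
\right.
\end{equation}
With the velocity $v=\nabla S$ and the material derivative $D_t=\partial_t+v\cdot\nabla$, this gives
\begin{equation}\label{euler-v}
D_tr+r\dv v=0,\qquad D_tv+\nabla r=-\nabla V.
\end{equation}
For $V=0$ this is the system of \cite{IT}, with $\kappa=1$ in the notation used there.

\begin{definition}
A \emph{regular solution} of \eqref{euler} consists of nonempty bounded open sets $\Omega_t$, $t\in[0,T]$, with smooth boundaries $\Gamma_t$ depending smoothly on $t$, and of functions $r,S$ which solve \eqref{euler} in $\Q=\{(t,x):x\in\Omega_t\}$, are smooth in $\overline\Q$, and satisfy
\[
r>0\ \text{ in }\Omega_t,\qquad r=0,\ \ \nabla r\neq0\ \text{ on }\Gamma_t .
\]
\end{definition}

If $V=0$, all smooth data of this form generate a regular solution on some time interval. Indeed, \cite[Theorems 2 and 4]{IT} give a solution of \eqref{euler-v} whose lifespan does not depend on the Sobolev index. The phase is then found from $D_tS=\frac12|v|^2-r-V$, and $v=\nabla S$ persists by Kelvin's theorem.

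\subsection{Scaling and the layer profile}
In the scaling of the physical vacuum problem, $r$ counts as a length and $t$ as the square root of a length. Then $\e$ counts as a length to the power $3/2$, so dispersion matters at distance
\[
h:=\e^{2/3}
\]
from $\Gamma_t$. The profile on this scale is the Hastings--McLeod function \cite{HM}, which is the solution of
\[
q''=2q^3+sq,\qquad q(s)\sim \operatorname{Ai}(s)\ \text{ as } s\to+\infty .
\]
It is smooth and positive on $\R$. We will use it in the form
\begin{equation}\label{profiles}
\nu(y)=\sqrt2\,q(-y),\qquad g=\frac{\nu'}{\nu},\qquad \Phi(y)=g(y)+\int_y^\infty g(y')^2\,dy' .
\end{equation}
Thus $\nu''=\nu^3-y\nu$, and $\nu\sim\sqrt y$ as $y\to+\infty$.

\subsection{The good variables}
Fix a regular solution. As in \cite{IT}, we stay in Eulerian coordinates and use $r$ both as an unknown and as a defining function. Since $\psi$ lives on all of $\R^d$, we continue $r$ to negative values.

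Extend $S$ to a smooth function on $[0,T]\times\R^d$, supported in $\{|x|<R\}$. Extend $r(0)$ to a smooth function which is negative off $\overline\Omega_0$ and equals $-1$ for $|x|\ge R$. Then solve the first equation in \eqref{euler} in the whole space. The flow of $v$ carries $\Omega_0$ onto $\Omega_t$, so the solution agrees with $r$ in $\Q$ and is negative off $\overline\Q$. From now on $r,S,v$ denote these extensions, and $r_\pm=\max(\pm r,0)$. We set
\begin{equation}\label{good}
\lambda=\Big(\frac12|\nabla r|^2+r^2\Big)^{1/3},\qquad y=\frac{r}{h\lambda},\qquad \beta=\dv v+D_t\log\lambda .
\end{equation}
The function $\lambda$ is smooth and positive, and it equals $1$ for $|x|\geq R$. The fast variable $y$ is merely dilated by the flow:
\begin{equation}\label{Dty}
D_ty=-\beta y .
\end{equation}
Finally, fix a smooth $\chi(x)>0$ which equals $1$ for $|x|\le R$ and $e^{-|x|}$ for large $|x|$. Our approximate solution is the nowhere vanishing function
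\begin{equation}\label{Psi}
\Psi=a\,e^{i\Theta/\e},\qquad a=\chi\,(h\lambda)^{1/2}\nu(y),\qquad \Theta=S+S_1,\qquad S_1=\frac{h^2\beta}{2\lambda}\,\Phi(y).
\end{equation}

\subsection{The distance functional}
Ifrim and Tataru \cite{IT} compare two gases occupying different domains by means of a nonlinear functional modeled on the energy of the linearized equation. For $\kappa=1$ it reads
\[
\int_{\Omega_1\cap\Omega_2}(r_1-r_2)^2+(r_1+r_2)|v_1-v_2|^2\,dx .
\]
They show that it can be propagated with no loss of derivatives, even though the two boundaries differ. Our functional, a relative energy which resembles theirs, is
\begin{equation}\label{dist}
\D=\int_{\R^d}(n-a^2)^2+\e^2a^2\Big|\nabla\frac{\psi}{\Psi}\Big|^2+Kn\,dx,\qquad K=\jx^2r_-^3 .
\end{equation}
Where $\psi=|\psi|e^{i\theta/\e}$, the middle term equals $n|\nabla\theta-\nabla\Theta|^2+\e^2a^2|\nabla(|\psi|/a)|^2$. Thus $\D$ consists of the two terms above, a quantum term which controls the layer, and a penalty on the mass lying outside $\Omega_t$.

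Implicit constants below may depend on $V$, $T$, the regular solution and its extension. They do not depend on $\e$, $t$ or $\psi$.

\subsection{The main results}
We start with the stability bound, which needs no assumption on the data.

\begin{theorem}[Stability]\label{t:stab}
Let $(r,S)$ be a regular solution on $[0,T]$. There are $\e_0,C>0$ such that for $0<\e\le\e_0$, every solution $\psi\in C([0,T];\Sigma)$ of \eqref{gp} satisfies, for all $t\in[0,T]$,
\begin{align}
\D(t)&\le C\big(\D(0)+\e^{10/3}\big),\label{stab1}\\
\|\psi(t)-\Psi(t)\|_{L^2}&\le\|\psi(0)-\Psi(0)\|_{L^2}+C\big(\e^{-1}\D(0)^{1/2}+\e^{2/3}\big).\label{stab2}
\end{align}
\end{theorem}

In particular, $n\to r_+$ in $L^2$ as soon as $\D(0)\to0$. The wave function itself is controlled once $\D(0)=o(\e^2)$. We call a family of data \emph{well prepared} if
\begin{equation}\label{prepared}
\D(0)\lesssim\e^{10/3},\qquad \|\psi(0)-\Psi(0)\|_{L^2}\lesssim\e^{2/3}.
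\end{equation}
One example is $\psi(0)=\Psi(0)$. In the next two theorems the constants also depend on those in \eqref{prepared}.

\begin{theorem}[Semiclassical limit]\label{t:wkb}
For well prepared data and small $\e$ we have, uniformly in $t\in[0,T]$,
\[
\big\|\psi-\sqrt{r_+}\,e^{iS/\e}\big\|_{L^2}\approx\e^{2/3},\qquad
\|n-r_+\|_{L^1}\approx\e^{4/3},\qquad
\|J-r_+v\|_{L^1}\lesssim\e^{4/3}.
\]
\end{theorem}

The first two bounds are two-sided, so these rates are optimal. They are set by the boundary layer, which we describe next. Let $N$ be the outer unit normal to $\Gamma_t$. At $z\in\Gamma_t$ put $\alpha=(2|\nabla r|)^{1/3}$. We will see that on $\Gamma_t$
\begin{equation}\label{beta}
\beta=\frac13\big(\dv v-2N\cdot\partial_Nv\big).
\end{equation}

\begin{theorem}[Boundary layer]\label{t:layer}
Let the data be well prepared and $\e$ small. For $z\in\Gamma_t$ and $s\in\R$ define
\[
\psi^\sharp(z,s)=\e^{-1/3}\big(\psi e^{-iS/\e}\big)\big(t,z+\e^{2/3}sN\big).
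\]
Then for each $L>0$, uniformly in $t\in[0,T]$,
\begin{equation}\label{layer}
\Big\|\sup_{|s|\le L}\Big|\psi^\sharp-\alpha q(\alpha s)\exp\Big(i\e^{1/3}\frac{\beta}{\alpha^2}\Phi(-\alpha s)\Big)\Big|\,\Big\|_{L^2(\Gamma_t)}\lesssim_L\e^{2/3}|\log\e|^{1/2}.
\end{equation}
The mass which lies beyond the free boundary is
\begin{equation}\label{mass}
\int_{\R^d\setminus\Omega_t}|\psi|^2\,dx=\e^{4/3}\int_0^\infty q^2\,ds\int_{\Gamma_t}\alpha\,d\sigma+O(\e^2).
\end{equation}
\end{theorem}

So at leading order the layer retains no memory of the past. It is determined by the instantaneous value of $|\nabla r|$. The motion first appears in the phase, through the strain $\beta$. When $d=1$, $\Gamma_t$ carries the counting measure and \eqref{layer} is a uniform bound.

Our last result concerns the data that arise in experiments.

\begin{theorem}[Ground states]\label{t:ground}
Let $V_0$ be smooth and of polynomial growth, with $V_0\ge c|x|-C$ for some $c>0$, and $|\nabla V_0|\lesssim1+|V_0|$. Let $\mu>\min V_0$ be a regular value of $V_0$, and let $\phi_\e\geq0$ minimize
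\[
\mathcal G(\phi)=\int\frac{\e^2}{2}|\nabla\phi|^2+(V_0-\mu)\phi^2+\frac12\phi^4\,dx .
\]
Then $\phi_\e\in\Sigma$, and the data $\phi_\e$ are well prepared for any regular solution with
\[
\Omega_0=\{V_0<\mu\},\qquad r(0)=\mu-V_0,\quad S(0)=0\ \text{ in }\Omega_0 .
\]
\end{theorem}

For $V=0$ the regular solution exists by \cite{IT}. Hence the free expansion of a condensate from any such trap is described by Theorems~\ref{t:wkb} and \ref{t:layer}, with no further hypothesis.

For harmonic traps $V_0=\frac12\sum\omega_j^2x_j^2$ and $V=\frac12\sum\tilde\omega_j(t)^2x_j^2$, the regular solution is the one found in \cite{CD,KSS}:
\[
r=\frac1{b_1\cdots b_d}\Big(\mu-\sum_j\frac{\omega_j^2x_j^2}{2b_j^2}\Big),\qquad v_j=\frac{\dot b_j}{b_j}x_j,\qquad
\ddot b_j+\tilde\omega_j^2b_j=\frac{\omega_j^2}{b_j\,b_1\cdots b_d},
\]
with $b_j(0)=1$, $\dot b_j(0)=0$. It is global, by Gronwall's inequality for $\sum\omega_j^{-2}(\dot b_j^2+b_j^2)+2/(b_1\cdots b_d)$. So these scaling laws are justified on every finite time interval.

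\begin{remark}
We treat only the cubic nonlinearity and smooth potential flows. Nothing is claimed after the Euler solution becomes singular, nor for the rough solutions of \cite{IT}.
\end{remark}

\subsection{Historical comments}

\subsubsection{The semiclassical limit}
The WKB approximation for \eqref{gp} was justified by G\'erard \cite{Ge} for analytic data and by Grenier \cite{Gr} for Sobolev data. Potentials were added in \cite{Ca07}, and more general nonlinearities in \cite{AC,CR}. These results allow the amplitude to vanish, but require it to be smooth. The limit is then a solution of the type constructed in \cite{MUK}, in which the pressure does not accelerate the vacuum boundary. For the integrable theory in one dimension see \cite{JLM}.

A second approach uses the modulated energy of Brenier \cite{Br}, as in the work of Lin and Zhang \cite{LZ}. It gives the convergence of $n$ and $J$. In our setting that energy is of size $\e^2|\log\e|$ even for $\psi=\Psi$, so it sees neither the phase nor the layer.

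\subsubsection{The stationary problem}
The Painlev\'e layer of a condensate at rest was derived in \cite{DPS}. Ground states were estimated by Ignat and Millot \cite{IM}. Their Painlev\'e asymptotics were proved by Gallo and Pelinovsky \cite{GP} for radial harmonic traps, and by Karali and Sourdis \cite{KS} for general traps in the plane. These are the results closest to Theorem~\ref{t:layer}, and our amplitude $a$ is modeled on them. In all of them the boundary is fixed and is prescribed by the trap. Theorem~\ref{t:ground} belongs to this circle of ideas, and we prove it in the form that we need.

\subsubsection{The physical vacuum}
Well-posedness in several dimensions is due to Coutand and Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM} in Lagrangian coordinates, and to Ifrim and Tataru \cite{IT} in Eulerian coordinates. The distance functional of \cite{IT} has since been adapted to incompressible fluids \cite{IPTT}. Among singular perturbations of the problem, we mention the spherically symmetric inviscid limit studied in \cite{HXY}, and the one dimensional Green--Naghdi system treated in \cite{LaM}. In the latter the dispersion degenerates at the boundary, which therefore survives. In \eqref{gp} the dispersion removes it.

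\subsubsection{Relative energies}
Dividing the wave function by a reference amplitude is a device of Lassoued and Mironescu \cite{LM}. It was used for vortex dynamics on a stationary background by Jerrard and Smets \cite{JS}. Proposition~\ref{p:identity} below is a version, with source terms, of the relative energy identity for quantum fluids in \cite{GLT,BGL}. Our contribution is the approximate solution \eqref{Psi} for a moving boundary, and the estimates which close this identity uniformly across the vacuum.

\subsection{An outline of the paper}

\subsubsection{Symbol classes}
In Section~\ref{s:symbols} we set up a calculus for functions of the fast variable $y$. By \eqref{Dty}, the material derivative costs nothing in this calculus.

\subsubsection{The approximate solution}
The residuals of $\Psi$ are computed in Section~\ref{s:approx}. The layer changes its width as the gas moves, and $S_1$ supplies the current needed for this.

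\subsubsection{Difference bounds}
Theorem~\ref{t:stab} is proved in Section~\ref{s:diff}. A Hardy inequality shows that $\D$ is coercive on both sides of $\Gamma_t$. The largest source term is a gradient, and we remove it by a correction of the functional of normal form type.

\subsubsection{Applications}
Section~\ref{s:limit} contains the proofs of Theorems~\ref{t:wkb} and \ref{t:layer}, and Section~\ref{s:ground} that of Theorem~\ref{t:ground}.

\section{Symbol classes}\label{s:symbols}

From here on $h$ is small. We will often use that $\e^2=h^3$ and $h\jy\approx h+|r|\lesssim1$.

\subsection{The profile}
The function $\nu$ has complete asymptotic expansions
\begin{equation}\label{nu}
\begin{aligned}
\nu(y)&\sim y^{1/2}\Big(1+\sum_{j\ge1}c_j^+y^{-3j}\Big), &&y\to+\infty,\\
\nu(y)&\sim c\,|y|^{-1/4}e^{-\frac23|y|^{3/2}}\Big(1+\sum_{j\ge1}c_j^-|y|^{-3j/2}\Big), &&y\to-\infty,
\end{aligned}
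\end{equation}
with $c>0$; see \cite{HM,FIKN}. They may be differentiated term by term, since the equation expresses $\nu''$ in terms of $\nu$, and $\nu'$ is recovered by interpolation.

We say that $F\in C^\infty(\R)$ has \emph{type} $(p,p')$ if for every $j\geq 0$
\[
|F^{(j)}(y)|\lesssim\jy^{p-j}\ \text{ for } y\ge0,\qquad |F^{(j)}(y)|\lesssim\jy^{p'-j}\ \text{ for }y\le0 .
\]

\begin{lemma}\label{l:profile}
The functions $g$, $G:=1-2yg$ and $\Phi$ have types $(-1,\frac12)$, $(-3,\frac32)$ and $(-1,2)$, respectively. We have $g\sim|y|^{1/2}$ as $y\to-\infty$, and
\begin{equation}\label{odes}
g'+g^2=\nu^2-y,\qquad \Phi''+2g\Phi'+G=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{nu}, $g=\frac1{2y}+O(y^{-4})$ at $+\infty$ and $g=|y|^{1/2}+O(|y|^{-1})$ at $-\infty$, with corresponding bounds for all derivatives. This gives the types. The first identity is the equation for $\nu$, and its derivative is $g''+2gg'=2g\nu^2-1$. Since $\Phi'=g'-g^2$, we get
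\[
\Phi''+2g\Phi'=g''-2g^3=2g(\nu^2-g'-g^2)-1=2yg-1 .\qedhere
\]
\end{proof}

\subsection{The calculus}

\begin{definition}
A family of smooth functions $F$ on $[0,T]\times\R^d$, depending on $h$, belongs to $\cS^{p,p'}$ if for all $j,l\geq0$, uniformly in $h$,
\[
|\nabla^lD_t^jF|\lesssim(h\jy)^{-l}\jy^{p}\ \text{ where }y\ge0,\qquad
|\nabla^lD_t^jF|\lesssim(h\jy)^{-l}\jy^{p'}\ \text{ where }y\le0 .
\]
\end{definition}

In formulas, $h^k\cS^{p,p'}$ also stands for an unspecified element of that class. By a \emph{coefficient} we mean a smooth function, independent of $h$, which is bounded together with all its derivatives. Examples are $r$, $v$, $\lambda^{\pm1}$ and $\beta$.

\begin{lemma}\label{l:calculus}
a) Exponents add under multiplication, and coefficients belong to $\cS^{0,0}$. Also
\[
D_t\cS^{p,p'}\subset\cS^{p,p'},\qquad \nabla\cS^{p,p'}\subset h^{-1}\cS^{p-1,p'-1},\qquad \cS^{p,p'}\subset h^{-1}\cS^{p-1,p'-1}.
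\]

b) If $F$ has type $(p,p')$ and $c$ is a coefficient, then $cF(y)\in\cS^{p,p'}$ and
\begin{equation}\label{chain}
\nabla\big(cF(y)\big)=cF'(y)\frac{\nabla r}{h\lambda}+\cS^{p,p'} .
\end{equation}

c) We have
\begin{equation}\label{gradr}
\lambda^{-2}|\nabla r|^2=2\lambda+h\cS^{1,1}.
\end{equation}
\end{lemma}

\begin{proof}
Part (a) follows from the Leibniz rule, the bound $h\jy\lesssim1$ and the relation $[D_t,\partial_j]=-\partial_jv\cdot\nabla$.

By \eqref{Dty}, $D_t^jy$ is $y$ times a coefficient, and so its spatial derivatives of positive order are $O(h^{-1})$. Hence $y\in\cS^{1,1}$. Part (b) now follows from the chain rule and the formula $\nabla y=(h\lambda)^{-1}\nabla r-y\nabla\log\lambda$.

For (c), note that $\lambda^{-2}|\nabla r|^2=2\lambda-2\lambda^{-2}r^2$ and $r^2=h\lambda r\,y$.
\end{proof}

\subsection{Integral bounds}
By \eqref{nu}, the amplitude satisfies
\begin{equation}\label{a-size}
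a^2\lesssim(h+|r|)\chi^2\ \text{ everywhere},\qquad a^2\approx_L h+|r|\ \text{ where } r\ge-Lh,
\end{equation}
the latter for each fixed $L$ and small $h$. Where $y\le0$ we also have $a^2\lesssim he^{-|y|}\chi^2$.

Since $\nabla r\ne0$ on $\Gamma_t$, the set $\{|x|\le R,\ |y|\le2^j\}$ has measure $O(2^jh)$ for all $j\ge0$. Summing over the $O(|\log h|)$ relevant values of $j$ gives
\begin{equation}\label{y-int}
\int_{|x|\le R}\jy^{-p}\,dx\lesssim h\ \ (p>1),\qquad \int_{|x|\le R}\jy^{-1}\,dx\lesssim h|\log h| .
\end{equation}
For $|x|\ge R$ we have $y=-1/h$, and $a$ is exponentially small in $1/h$. Together these facts prove the following.

\begin{lemma}\label{l:int}
Assume that $|F|\lesssim\jy^{p}$ where $y\ge0$, and that $|F|\lesssim\jx^M\jy^M$ for some $M$ where $y\le0$. Then
\[
\int|F|a^2\,dx\lesssim h^2\ \text{ if }p<-2,\qquad \int|F|a^2\,dx\lesssim h^2|\log h|\ \text{ if }p=-2 .
\]
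In particular $\int Ka^2\,dx\lesssim h^5$.
\end{lemma}

\section{The approximate solution}\label{s:approx}

Let $w=\nabla\Theta$, and let $D=\partial_t+w\cdot\nabla$ be the corresponding material derivative. We introduce the two residuals
\[
m=2D\log a+\dv w,\qquad P=\Theta_t+\frac12|w|^2+V+a^2-\frac{\e^2\Delta a}{2a}.
\]
A direct computation shows that
\begin{equation}\label{Psi-eq}
i\e\Psi_t+\frac{\e^2}2\Delta\Psi=\Big(V+a^2-P+\frac{i\e}2m\Big)\Psi .
\end{equation}

\begin{proposition}\label{p:approx}
a) We have $S_1\in h^2\cS^{-1,2}$. The field $w$ is supported in $\{|x|\le R\}$ and satisfies $|w|+|\nabla w|\lesssim1$. The operator $D$ maps each class $\cS^{p,p'}$ to itself.

b) The function $B:=a^2-r-\dfrac{\e^2\Delta a}{2a}$ belongs to $h^2\cS^{-1,2}$.

c) We have $m\in h\cS^{-2,5/2}$.

d) We can write $P=P_0+P_1$, where $P_1\in h^2\cS^{-1,2}$ and $|P_0|+|\nabla P_0|^2\lesssim K$.
\end{proposition}

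\begin{proof}
a) The first claim follows from Lemmas~\ref{l:profile} and \ref{l:calculus}. It implies that
\[
\nabla S_1\in h\cS^{-2,1},\qquad \nabla^2S_1\in\cS^{-3,0},
\]
and both are bounded. Also $\nabla S_1\cdot\nabla$ maps $\cS^{p,p'}$ to $\cS^{p-3,p'}$, which gives the claim about $D=D_t+\nabla S_1\cdot\nabla$. Both $S$ and $\beta$ vanish for $|x|\geq R$, hence so does $w$.

\medskip

For $|x|\ge R$ the amplitude is a small constant times $\chi$. There $m=0$, and $B$ is bounded together with all its derivatives. Since $h\jy\approx1$ in that region, this is all that (b) and (c) require. So in their proofs we may take $\chi=1$. Then
\begin{equation}\label{loga}
\nabla\log a=g(y)\frac{\nabla r}{h\lambda}+\frac12G(y)\nabla\log\lambda ,
\end{equation}
and the two terms belong to $h^{-1}\cS^{-1,1/2}$ and $\cS^{-3,3/2}$, respectively.

\medskip

b) From \eqref{loga} and \eqref{chain} we obtain
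\[
\Delta\log a=g'\frac{|\nabla r|^2}{h^2\lambda^2}+h^{-1}\cS^{-1,1/2},\qquad
|\nabla\log a|^2=g^2\frac{|\nabla r|^2}{h^2\lambda^2}+h^{-1}\cS^{-4,2}.
\]
Their sum is $\Delta a/a$. The function $g'+g^2=\nu^2-y$ has type $(-2,1)$. Hence, by \eqref{gradr},
\[
\frac{\e^2\Delta a}{2a}=h\lambda(\nu^2-y)+h^2\cS^{-1,2}=a^2-r+h^2\cS^{-1,2}.
\]

c) We split $m$ as
\[
m=(2D_t\log a+\dv v)+\Delta S_1+2\nabla S_1\cdot\nabla\log a .
\]
By \eqref{Dty}, the first part is exactly
\[
D_t\log\lambda-2\beta yg+\dv v=\beta G .
\]
For the other two, \eqref{chain} gives
\[
\nabla S_1=\frac{h\beta}{2\lambda^2}\Phi'\,\nabla r+h^2\cS^{-1,2}.
\]
We take the divergence of this relation, and we also multiply it by \eqref{loga}. Using \eqref{gradr} in both cases, we get
\[
\Delta S_1=\beta\Phi''+h\cS^{-2,1},\qquad 2\nabla S_1\cdot\nabla\log a=2\beta g\Phi'+h\cS^{-2,5/2}.
\]
The three leading terms cancel by \eqref{odes}.

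\medskip

d) We take
\[
P_0=S_t+\frac12|\nabla S|^2+V+r,\qquad P_1=D_tS_1+\frac12|\nabla S_1|^2+B .
\]
The claim for $P_1$ follows from (a) and (b). The function $P_0$ is smooth and independent of $h$. It vanishes in $\Q$, and therefore to infinite order on $\Gamma_t$. For $|x|\ge R$ it equals $V-1$, where $|V|\lesssim\jx^2$ and $|\nabla V|\lesssim\jx$.
\end{proof}

Combining the proposition with \eqref{a-size} and Lemma~\ref{l:int}, we obtain the bounds
\begin{equation}\label{sources}
\int a^4m^2+\e^2|\nabla m|^2a^2+|P_1m|a^2\,dx\lesssim h^5,\qquad
\|Pa\|_{L^2}+\e\|ma\|_{L^2}\lesssim h^{5/2}.
\end{equation}
Indeed, where $y\geq0$ each of $a^2m^2$, $\e^2|\nabla m|^2$ and $|P_1m|$ is $O(h^3\jy^{-3})$, while $P^2+\e^2m^2=O(h^4\jy^{-2})$. Where $y\le0$ they satisfy the same bounds in $h$, with polynomial weights in $x$ and $y$.

\section{Difference bounds and the stability result}\label{s:diff}

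\subsection{Coercivity}
In this subsection the time is fixed and $\psi\in\Sigma$ is arbitrary. We write
\[
f=\frac\psi\Psi,\qquad u=|\psi|-a .
\]
Outside $\Omega_t$ the amplitude decays rapidly, so the term $(n-a^2)^2$ no longer controls $u^2$. The quantum term in $\D$ makes up for this.

\begin{lemma}\label{l:coercive}
We have
\begin{equation}\label{coercive}
\int(h+|r|)\,u^2\,dx\lesssim\D+h^5 .
\end{equation}
\end{lemma}

\begin{proof}
We use a small constant $\ell>0$ and a large constant $L$, and we assume that $4Lh<\ell$.

Where $r\ge-2Lh$, \eqref{a-size} gives $(h+|r|)u^2\lesssim_La^2u^2\le(n-a^2)^2$. Where $r\le-\ell/2$, we have $(h+|r|)u^2\lesssim_\ell K(n+a^2)$. By Lemma~\ref{l:int}, both regions contribute $O_{\ell,L}(\D+h^5)$.

It remains to consider the region between them. Let $k=\e\nabla\log a$. Since $|f|=1+u/a$ and $|\nabla|f||\le|\nabla f|$, we have
\[
\|\e\nabla u-ku\|_{L^2}=\e\big\|a\nabla|f|\big\|_{L^2}\le\D^{1/2}.
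\]
For a compactly supported Lipschitz vector field $\xi$, integration by parts then gives the Hardy inequality
\begin{equation}\label{hardy}
\int\Big(k\cdot\xi+\frac\e2\dv\xi\Big)u^2\,dx=-\int u\,\xi\cdot(\e\nabla u-ku)\,dx\le\D^{1/2}\|\xi u\|_{L^2}.
\end{equation}

Let $E=\{-\ell\le r\le-Lh\}$. For small $\ell$ we have $|\nabla r|\gtrsim1$ in $E$. For large $L$, Lemma~\ref{l:profile} gives $h^{1/2}g\gtrsim|r|^{1/2}$ and $\e|G|\lesssim|r|^{3/2}$ there. So by \eqref{loga} we may fix $\ell$ such that
\[
k\cdot\nabla r\gtrsim|r|^{1/2}\quad\text{in }E,
\]
uniformly for large $L$. We choose $\xi=\theta(r)|r|^{1/2}\nabla r$. Here $0\le\theta\le1$ is supported in $[-\ell,-Lh]$, equals $1$ on $[-\ell/2,-2Lh]$, and satisfies $|\theta'(r)|\lesssim|r|^{-1}$. Then in $E$
\[
k\cdot\xi\gtrsim\theta|r|,\qquad|\xi|^2\lesssim\theta|r|,\qquad\e|\dv\xi|\lesssim\e|r|^{-1/2}\le L^{-3/2}|r| .
\]
Thus \eqref{hardy} yields
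\[
\int\theta|r|u^2\,dx\lesssim\D+L^{-3/2}\int_E|r|u^2\,dx ,
\]
with a constant independent of $L$. We fix $L$ so large that the part of the last integral where $\theta=1$ is absorbed on the left. The rest of $E$ lies in the two regions already treated.
\end{proof}

The next bound handles the expressions which are linear in $n-a^2$.

\begin{lemma}\label{l:pairing}
Let $F\in h^2\cS^{-1,2}$ and $h\le\eta\le1$. Then
\[
\int|F|\,|n-a^2|\,dx\lesssim\eta\D+\eta^{-1}\Big(\int Kn\,dx+h^5\Big).
\]
\end{lemma}

\begin{proof}
We use $|n-a^2|\le2a|u|+u^2$. Lemma~\ref{l:int} gives $\int F^2a^2(h+|r|)^{-1}dx\lesssim h^5$. So by \eqref{coercive},
\[
\int|F|\,a|u|\,dx\lesssim h^{5/2}(\D+h^5)^{1/2}\lesssim\eta\D+\eta^{-1}h^5 .
\]
For the second term we have
\[
|F|\lesssim h^2+r_-^2\lesssim\eta(h+|r|)+\eta^{-1}K .
\]
We conclude by \eqref{coercive}, the inequality $u^2\le n+a^2$, and Lemma~\ref{l:int}.
\end{proof}

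\subsection{The relative energy identity}
Now let $\psi$ be a Schwartz solution of \eqref{gp}. We define real vector fields $X,Y$ by
\[
X+iY=\e a^2\bar f\,\nabla f,\qquad\text{so that}\qquad|X+iY|=\sqrt n\;\e a|\nabla f| .
\]
Then $J=nw+Y$, and therefore
\begin{equation}\label{continuity}
Dn+n\dv w=-\dv Y,\qquad Da^2+a^2\dv w=a^2m .
\end{equation}
We will differentiate integrals with the formula $\frac d{dt}\int F\,dx=\int DF+F\dv w\,dx$. All integrations by parts below are legitimate, because $\nabla\Psi/\Psi$ has bounded derivatives for fixed $\e$, and so $a\nabla^lf$ is a Schwartz function for every $l$.

\begin{proposition}\label{p:identity}
The functional $H=\frac12\int\e^2a^2|\nabla f|^2+(n-a^2)^2\,dx$ satisfies
\begin{equation}\label{identity}
\begin{aligned}
\frac{dH}{dt}={}&-\int\e^2a^2\,\partial_jw_l\,\re(\partial_j\bar f\,\partial_lf)+\frac12(\dv w)(n-a^2)^2\,dx\\
&-\int a^2m\,(n-a^2)+\frac\e2\nabla m\cdot X+\nabla P\cdot Y\,dx .
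\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Let $W=n-a^2+P$. From \eqref{gp} and \eqref{Psi-eq} we find
\begin{equation}\label{f-eq}
Df=\frac{i\e}{2a^2}\dv(a^2\nabla f)-\frac i\e Wf-\frac m2f .
\end{equation}
Using \eqref{continuity} and $D\partial_jf=\partial_jDf-\partial_jw_l\,\partial_lf$, we get
\[
\frac d{dt}\frac{\e^2}2\int a^2|\nabla f|^2dx=\e^2\int\frac m2a^2|\nabla f|^2-a^2\partial_jw_l\re(\partial_j\bar f\,\partial_lf)+a^2\re(\nabla\bar f\cdot\nabla Df)\,dx .
\]
We substitute \eqref{f-eq} in the last term. The first term of \eqref{f-eq} contributes nothing, as one sees by integrating by parts. The second contributes $-\int\nabla W\cdot Y\,dx$. The third contributes
\[
-\frac{\e^2}2\int ma^2|\nabla f|^2\,dx-\frac\e2\int\nabla m\cdot X\,dx ,
\]
and the first of these integrals cancels the other term containing $m|\nabla f|^2$.

On the other hand, \eqref{continuity} gives
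\[
\frac d{dt}\frac12\int(n-a^2)^2dx=\int-\frac12(\dv w)(n-a^2)^2+\nabla(n-a^2)\cdot Y-a^2m\,(n-a^2)\,dx .
\]
In the sum, the terms $\nabla(n-a^2)\cdot Y$ cancel.
\end{proof}

\subsection{The energy estimate}
A direct estimate of the term $\nabla P_1\cdot Y$ in \eqref{identity} would leave an error $h^4$. To reach $h^5$ we use the fact that $DP_1$ has the same size as $P_1$.

\begin{proof}[Proof of Theorem~\ref{t:stab}]
For fixed $\e$ the functional $\D$ is continuous on $\Sigma$. By density and continuous dependence on the data, we may assume that $\psi$ is a Schwartz solution.

\medskip

\textbf{1. The modified functional.}
By Lemma~\ref{l:pairing} with a small fixed $\eta$, there is a constant $C_1$ such that
\[
\Big|\int P_1(n-a^2)\,dx\Big|\le\frac14\D+C_1\Big(\int Kn\,dx+h^5\Big).
\]
It follows that
\[
\tilde\D:=H+\int P_1(n-a^2)\,dx+\Big(C_1+\frac12\Big)\int Kn\,dx+(C_1+1)h^5
\]
satisfies $\tilde\D\approx\D+h^5$. By Gronwall's inequality, \eqref{stab1} will follow from
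\begin{equation}\label{goal}
\frac d{dt}\tilde\D\lesssim\D+h^5 .
\end{equation}

\textbf{2. The first two terms.}
From \eqref{continuity} we have
\[
\frac d{dt}\int P_1(n-a^2)\,dx=\int DP_1\,(n-a^2)+\nabla P_1\cdot Y-P_1a^2m\,dx .
\]
The middle term cancels the contribution of $P_1$ to \eqref{identity}. The first term is $O(\D+h^5)$ by Lemma~\ref{l:pairing}, because $DP_1\in h^2\cS^{-1,2}$. The last term is $O(h^5)$ by \eqref{sources}.

We turn to the remaining terms in \eqref{identity}. The first line is $O(\D)$, since $\nabla w$ is bounded. By the Cauchy--Schwarz inequality, the rest is bounded by a constant times
\[
\D+\int a^4m^2+\big(\e^2|\nabla m|^2+|\nabla P_0|^2\big)n\,dx .
\]
Here $\int a^4m^2dx\lesssim h^5$ by \eqref{sources}, and $|\nabla P_0|^2n\lesssim Kn$. For the last piece we use $n\le2a^2+2u^2$. The contribution of $a^2$ is covered by \eqref{sources}. That of $u^2$ is covered by \eqref{coercive}, since Proposition~\ref{p:approx}(c) gives
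\[
\e^2|\nabla m|^2\lesssim h^3+r_-^3\lesssim h+|r| .
\]

\textbf{3. The penalty.}
Again by \eqref{continuity},
\[
\frac d{dt}\int Kn\,dx=\int DK\,n+\nabla K\cdot Y\,dx .
\]
As $\nabla r$ has compact support, $|\nabla K|^2\lesssim K$, and the second term is $O(\D)$. Where $r<0$ we have
\[
Dr=-r\dv v+\nabla S_1\cdot\nabla r=O(h+r_-),
\]
and both $Dr$ and $w$ vanish for $|x|\ge R$. Hence $|DK|\lesssim K+hr_-^2$. Finally, Lemma~\ref{l:int} and \eqref{coercive} give
\[
\int hr_-^2\,n\,dx\lesssim\int hr_-^2(a^2+u^2)\,dx\lesssim\D+h^5 .
\]
This proves \eqref{goal}, and with it \eqref{stab1}, as $h^5=\e^{10/3}$.

\medskip

\textbf{4. The $L^2$ bound.}
Subtracting \eqref{Psi-eq} from \eqref{gp}, we obtain
\[
\Big(i\e\partial_t+\frac{\e^2}2\Delta-V-n\Big)(\psi-\Psi)=\Big(n-a^2+P-\frac{i\e}2m\Big)\Psi .
\]
The potential $V+n$ is real. So the standard $L^2$ estimate, the boundedness of $a$ and \eqref{sources} give
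\[
\|(\psi-\Psi)(t)\|_{L^2}\le\|(\psi-\Psi)(0)\|_{L^2}+\frac C\e\int_0^t\D(t')^{1/2}+h^{5/2}\,dt' .
\]
Since $\e^{-1}h^{5/2}=\e^{2/3}$, the bound \eqref{stab2} follows from \eqref{stab1}.
\end{proof}

\section{The semiclassical limit}\label{s:limit}

In this section the data are well prepared. By Theorem~\ref{t:stab} and Lemma~\ref{l:coercive} we have, uniformly in time,
\begin{equation}\label{known}
\D\lesssim h^5,\qquad\|\psi-\Psi\|_{L^2}\lesssim h,\qquad\|(h+|r|)^{1/2}u\|_{L^2}\lesssim h^{5/2},\qquad\|u\|_{L^2}\lesssim h^2 .
\end{equation}

\subsection{The boundary layer}

\begin{proof}[Proof of Theorem~\ref{t:layer}]
We first check \eqref{beta}. Differentiating $D_tr=-r\dv v$ in $x$ and restricting to $\Gamma_t$, we find $D_t\log|\nabla r|=-N\cdot\partial_Nv-\dv v$. On $\Gamma_t$ we also have $D_t\log\lambda=\frac23D_t\log|\nabla r|$. This gives \eqref{beta}.

Next we use the coordinates $x=z+\tau N(z)$, with $z\in\Gamma_t$ and $|\tau|\le\tau_0$, where $\tau_0$ is small and independent of $t$. On the interval $I=[-\tau_0,Lh]$ we have $a^2\approx_Lh+|\tau|$ by \eqref{a-size}, and so $\int_Ia^{-2}d\tau\lesssim_L|\log h|$. The function $f$ is absolutely continuous on almost every normal segment, and there
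\[
\sup_I|f-1|^2\lesssim_L\int_{-\tau_0}^{-\tau_0/2}|f-1|^2\,d\tau+|\log h|\int_Ia^2|\partial_\tau f|^2\,d\tau .
\]
Integrating in $z$ and using \eqref{known}, we obtain
\begin{equation}\label{ratio}
\big\|\sup_I|f-1|\big\|_{L^2(\Gamma_t)}^2\lesssim_L\|\psi-\Psi\|_{L^2}^2+|\log h|\,\e^{-2}\D\lesssim h^2|\log h| .
\end{equation}

On $\Gamma_t$ we have $\lambda=\alpha^2/2$ and $|\nabla r|/\lambda=\alpha$. Hence at the point $x=z+hsN$,
\begin{equation}\label{taylor}
\lambda=\frac{\alpha^2}2+O(h|s|),\qquad y=-\alpha s+O(hs^2).
\end{equation}
For $|s|\le L$, the definition \eqref{Psi} then gives
\[
h^{-1/2}\Psi e^{-iS/\e}=\alpha q(\alpha s)\exp\Big(ih^{1/2}\frac\beta{\alpha^2}\Phi(-\alpha s)\Big)+O_L(h).
\]
Since $\psi=f\Psi$, this and \eqref{ratio} prove \eqref{layer}.

For \eqref{mass}, note that the points of $\R^d\setminus\Omega_t$ at distance at least $\tau_0$ from $\Gamma_t$ contribute an exponentially small amount to $\int a^2dx$. For $0\le hs\le\tau_0$, \eqref{taylor} and \eqref{nu} give
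\[
a^2=h\alpha^2q(\alpha s)^2+O(h^2e^{-cs}),\qquad dx=h(1+O(hs))\,ds\,d\sigma .
\]
Therefore
\[
\int_{\R^d\setminus\Omega_t}a^2\,dx=h^2\int_0^\infty q^2\,ds\int_{\Gamma_t}\alpha\,d\sigma+O(h^3).
\]
Because $\|u\|_{L^2}\lesssim h^2$, replacing $a$ by $|\psi|$ changes the left side by $O(h^3)=O(\e^2)$.
\end{proof}

\subsection{The convergence rates}

\begin{proof}[Proof of Theorem~\ref{t:wkb}]
Both lower bounds follow from \eqref{mass}, as $r_+=0$ outside $\Omega_t$.

For the upper bounds, \eqref{nu} shows that $|\nu-\sqrt{y_+}|+|\nu^2-y_+|\lesssim\jy^{-2}$. So \eqref{y-int} gives
\[
\|a-\sqrt{r_+}\|_{L^2}\lesssim h,\qquad\|a^2-r_+\|_{L^1}\lesssim h^2,\qquad\|a^2-r_+\|_{L^2}\lesssim h^{3/2} .
\]
By Lemma~\ref{l:int} we also have $\e^{-1}\|aS_1\|_{L^2}\lesssim h^{3/2}|\log h|^{1/2}$. Hence
\[
\big\|\psi-\sqrt{r_+}e^{iS/\e}\big\|_{L^2}\le\|\psi-\Psi\|_{L^2}+\e^{-1}\|aS_1\|_{L^2}+\|a-\sqrt{r_+}\|_{L^2}\lesssim h .
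\]
Next, \eqref{a-size} and \eqref{known} give
\[
\|n-a^2\|_{L^1}\le\int2a|u|+u^2\,dx\lesssim h^{5/2},
\]
and the bound for the density follows. For the current we write
\[
J-r_+v=Y+(n-a^2)w+a^2\nabla S_1+(a^2-r_+)v .
\]
Since $\|Y\|_{L^1}\le\|\psi\|_{L^2}\D^{1/2}$, the four terms have $L^1$ norms $O(h^{5/2})$, $O(h^{5/2})$, $O(h^3|\log h|)$ and $O(h^2)$, respectively.
\end{proof}

\begin{remark}
The corrector $S_1$ need not be present in the data. If $\psi(0)=ae^{iS/\e}$, then Lemma~\ref{l:int} gives $\D(0)=\int a^2(|\nabla S_1|^2+K)\,dx\lesssim h^4$. In that case \eqref{stab2} still yields the WKB approximation in $L^2$, with error $O(\e^{1/3})$.
\end{remark}

\section{Ground states}\label{s:ground}

Here we prove Theorem~\ref{t:ground}. All functions are evaluated at $t=0$, and we write $\phi=\phi_\e$ and $U=V_0-\mu$. A nonnegative minimizer exists by the direct method, and it solves
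\begin{equation}\label{EL}
-\frac{\e^2}2\Delta\phi+U\phi+\phi^3=0 .
\end{equation}

\subsection{The exterior mass}
For $M>0$ let $\theta=\min(U_+,M)$. Testing \eqref{EL} with $\theta^2\phi$, we obtain the Agmon type inequality
\[
\int\theta^2U\phi^2\,dx\le\frac{\e^2}2\int|\nabla\theta|^2\phi^2\,dx\le Ch^3\int_{0<U<M}(1+U^2)\phi^2\,dx .
\]
If $C_2$ is large and $h$ is small, then $Ch^3(1+U^2)\le\frac12U^3$ wherever $U\ge C_2h$. We absorb that part of the integral on the left and let $M\to\infty$. Since $K\lesssim U_+^3$, this gives
\[
\int K\phi^2\,dx\lesssim h^3\int_{0<U<C_2h}\phi^2\,dx .
\]
In particular $\phi\in\Sigma$, so the distance $\D$ associated to $\phi$ is finite. The set $\{0<U<C_2h\}$ has measure $O(h)$, and $a^2\lesssim h$ there. Therefore
\begin{equation}\label{agmon}
\int K\phi^2\,dx\lesssim h^5+h^{7/2}\D^{1/2}.
\end{equation}

\subsection{The comparison of energies}
In $\Omega_0$ we have $S=0$. Hence $v=0$ and $r_t=0$ there, and so $\beta=0$ as well. It follows that $S$ and $\beta$ vanish to infinite order on $\Gamma_0$, and that
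\begin{equation}\label{phase0}
|\Theta|+|w|\lesssim r_-^3 .
\end{equation}
Since $\phi$ is real, $\e^2a^2|\nabla f|^2=\e^2a^2|\nabla(\phi/a)|^2+|w|^2\phi^2$. Thus
\[
\D\le2H_0+C\int K\phi^2\,dx,\qquad H_0:=\frac12\int\e^2a^2\Big|\nabla\frac\phi a\Big|^2+(\phi^2-a^2)^2\,dx .
\]
An integration by parts, together with the minimality of $\phi$, gives
\[
0\ge\mathcal G(\phi)-\mathcal G(a)=H_0+\int(U+r+B)(\phi^2-a^2)\,dx ,
\]
where $B$ is the function in Proposition~\ref{p:approx}(b).

The smooth function $U+r$ vanishes in $\Omega_0$, is bounded below, and has polynomial growth. So its negative part is $O(K)$, and $\int|U+r|a^2dx\lesssim h^5$ by Lemma~\ref{l:int}. To the term containing $B$ we apply Lemma~\ref{l:pairing} with a small fixed $\eta$. We arrive at
\[
\D\le\frac12\D+C\int K\phi^2\,dx+Ch^5 .
\]
In view of \eqref{agmon}, this implies $\D\lesssim h^5$.

Finally, as $\phi\ge0$, Lemma~\ref{l:coercive} gives $\|\phi-a\|_{L^2}\lesssim h^2$. By \eqref{phase0} and Lemma~\ref{l:int},
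\[
\|a-\Psi\|_{L^2}\le\e^{-1}\|a\Theta\|_{L^2}\lesssim h^{5/2}.
\]
So both conditions in \eqref{prepared} hold, and Theorem~\ref{t:ground} is proved. \qed

\begin{thebibliography}{99}

\bibitem{AC} T.~Alazard and R.~Carles. Supercritical geometric optics for nonlinear Schr\"odinger equations. \emph{Arch. Ration. Mech. Anal.} 194 (2009).

\bibitem{Br} Y.~Brenier. Convergence of the Vlasov--Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{BGL} D.~Bresch, M.~Gisclon and I.~Lacroix-Violet. On Navier--Stokes--Korteweg and Euler--Korteweg systems: application to quantum fluids models. \emph{Arch. Ration. Mech. Anal.} 233 (2019).

\bibitem{Ca07} R.~Carles. WKB analysis for nonlinear Schr\"odinger equations with potential. \emph{Comm. Math. Phys.} 269 (2007).

\bibitem{Ca11} R.~Carles. Nonlinear Schr\"odinger equation with time dependent potential. \emph{Commun. Math. Sci.} 9 (2011).

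\bibitem{CD} Y.~Castin and R.~Dum. Bose--Einstein condensates in time dependent traps. \emph{Phys. Rev. Lett.} 77 (1996).

\bibitem{CR} D.~Chiron and F.~Rousset. Geometric optics and boundary layers for nonlinear-Schr\"odinger equations. \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{CS} D.~Coutand and S.~Shkoller. Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum. \emph{Arch. Ration. Mech. Anal.} 206 (2012).

\bibitem{DPS} F.~Dalfovo, L.~Pitaevskii and S.~Stringari. Order parameter at the boundary of a trapped Bose gas. \emph{Phys. Rev. A} 54 (1996).

\bibitem{FIKN} A.~Fokas, A.~Its, A.~Kapaev and V.~Novokshenov. \emph{Painlev\'e Transcendents: The Riemann--Hilbert Approach}. American Mathematical Society, 2006.

\bibitem{GP} C.~Gallo and D.~Pelinovsky. On the Thomas--Fermi ground state in a harmonic potential. \emph{Asymptot. Anal.} 73 (2011).

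\bibitem{Ge} P.~G\'erard. Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire. \emph{S\'eminaire EDP, \'Ecole Polytechnique}, 1992--1993.

\bibitem{GLT} J.~Giesselmann, C.~Lattanzio and A.~Tzavaras. Relative energy for the Korteweg theory and related Hamiltonian flows in gas dynamics. \emph{Arch. Ration. Mech. Anal.} 223 (2017).

\bibitem{Gr} E.~Grenier. Semiclassical limit of the nonlinear Schr\"odinger equation in small time. \emph{Proc. Amer. Math. Soc.} 126 (1998).

\bibitem{HM} S.~P.~Hastings and J.~B.~McLeod. A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg--de Vries equation. \emph{Arch. Ration. Mech. Anal.} 73 (1980).

\bibitem{HXY} S.~Hu, Z.~Xin and Y.~Yuan. Expanding solutions to the compressible Navier--Stokes equations with degenerate viscosities in spherical symmetry: global existence and inviscid limit. arXiv:2608.25394.

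\bibitem{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru and M.~A.~Taylor. Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations. arXiv:2309.05625.

\bibitem{IT} M.~Ifrim and D.~Tataru. The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 41 (2024).

\bibitem{IM} R.~Ignat and V.~Millot. The critical velocity for vortex existence in a two-dimensional rotating Bose--Einstein condensate. \emph{J. Funct. Anal.} 233 (2006).

\bibitem{JM} J.~Jang and N.~Masmoudi. Well-posedness of compressible Euler equations in a physical vacuum. \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem{JS} R.~Jerrard and D.~Smets. Vortex dynamics for the two-dimensional non-homogeneous Gross--Pitaevskii equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 14 (2015).

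\bibitem{JLM} S.~Jin, C.~D.~Levermore and D.~W.~McLaughlin. The semiclassical limit of the defocusing NLS hierarchy. \emph{Comm. Pure Appl. Math.} 52 (1999).

\bibitem{KSS} Yu.~Kagan, E.~L.~Surkov and G.~V.~Shlyapnikov. Evolution of a Bose gas in anisotropic time-dependent traps. \emph{Phys. Rev. A} 55 (1997).

\bibitem{KS} G.~Karali and C.~Sourdis. The ground state of a Gross--Pitaevskii energy with general potential in the Thomas--Fermi limit. \emph{Arch. Ration. Mech. Anal.} 217 (2015).

\bibitem{LaM} D.~Lannes and G.~M\'etivier. The shoreline problem for the one-dimensional shallow water and Green--Naghdi equations. arXiv:1710.03651.

\bibitem{LM} L.~Lassoued and P.~Mironescu. Ginzburg--Landau type energy with discontinuous constraint. \emph{J. Anal. Math.} 77 (1999).

\bibitem{LZ} F.~Lin and P.~Zhang. Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain. \emph{Arch. Ration. Mech. Anal.} 179 (2006).

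\bibitem{MUK} T.~Makino, S.~Ukai and S.~Kawashima. Sur la solution \`a support compact de l'\'equation d'Euler compressible. \emph{Japan J. Appl. Math.} 3 (1986).

\bibitem{St} S.~Stringari. Collective excitations of a trapped Bose-condensed gas. \emph{Phys. Rev. Lett.} 77 (1996).

\end{thebibliography}

\end{document}
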